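\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sm}{{\mathcal S}m}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\holim}{holim}
\title{Mixed motives and smooth representations\\ of automorphism groups of fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
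Let $F$ be a universal domain over a field $k$ of characteristic zero. Voevodsky's triangulated category of motives over $k$, with rational coefficients, is identified with a full subcategory of the derived category of smooth graded representations of $\Aut(F/k)$ endowed with an action of the exterior algebra of $F^{\times}$. In particular, Chow groups and motivic cohomology are Ext groups of smooth representations. No conjecture on algebraic cycles is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}
Fix a field $k$ of characteristic zero and an algebraically closed extension $F$ of $k$ of countably infinite transcendence degree. Put $G=\Aut(F/k)$. A representation of $G$ over $\Q$ is {\sl smooth} if every vector is fixed by $\Aut(F/L)$ for some finitely generated extension $L$ of $k$ in $F$. These representations form an abelian category $\Sm_G$.

For algebraically closed $k$, Rovinsky embedded pure motives modulo numerical equivalence, as a full subcategory, into graded smooth representations of $G$ \cite[Theorem 1.1]{R1}. He computed several groups $\Ext^1$ in $\Sm_G$ and noticed that they resemble those expected between mixed motives \cite[\S5.1]{R1}. He later raised the question of describing mixed motives in the same terms \cite[\S2.2]{R2}. Two problems in the introduction of \cite{JR} make this more precise: to compare Ext groups of smooth representations with motivic ones, and to relate mixed motives to a category of representations containing $F^{\times}$. As far as I know, the published comparisons concern Hom groups, Ext groups for motives of level at most one, and the vanishing of the cohomology of $G$. This paper treats all mixed motives and all Ext groups, in the triangulated setting.

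Let $\Lambda$ be the exterior algebra of $F^{\times}\otimes\Q$. Denote by $\Sm_G(\Lambda)$ the abelian category of graded $\Lambda$-modules $W=\bigoplus_{n\in{\mathbb Z}}W_n$ with a compatible smooth action of $G$. Its definition involves no algebraic geometry. Let $\DM(k)$ be Voevodsky's category of motives with rational coefficients, including the non-effective and non-compact ones. Evaluation at $F$ attaches to a motive $M$ a complex $\M(M)$ in $\Sm_G(\Lambda)$ with
$$H^i\M(M)_n=\Hom_{\DM(F)}(\Q,M_F(n)[n+i]),$$
cf. \S\ref{Phi}. For instance, $H^0\M(\Q)$ is the Milnor ring $K^M_*(F)_{\Q}$. If $X$ is smooth and projective and $\M(X):=\M(M(X))$, then $H^{-j}\M(X)_{-j}=CH_j(X_F)_{\Q}$. The representations attached to pure motives in \cite{R1} are built from quotients of such Chow groups.

\begin{theorem}\label{main}
\begin{enumerate}
\item The functor $\M:\DM(k)\longrightarrow D(\Sm_G(\Lambda))$ is fully faithful.
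\item For any smooth $k$-variety $X$, with $\{q\}$ denoting the shift of grading,
\begin{align*}
H^p(X,\Q(q))&=\Ext^{p-q}_{\Sm_G(\Lambda)}(\M(X),\M(\Q)\{q\}),\\
CH^q(X)_{\Q}&=\Ext^q_{\Sm_G(\Lambda)}(\M(X),K^M_*(F)_{\Q}\{q\}).
\end{align*}
\item The functor $N\mapsto N(F)$ from Rost's cycle modules over $k$ with rational coefficients to $\Sm_G(\Lambda)$ is fully faithful. Its essential image is closed under extensions.
\item In terms of plain smooth representations, for any motives $M,M'$,
$$\RHom_{\DM(k)}(M,M')\simeq\holim_{n\to+\infty}\RHom_{\Sm_G}(\M(M)_n,\M(M')_n).$$
\end{enumerate}
\end{theorem}

D\'eglise \cite{Deg} proved that an object of the heart of $\DM(k)$ is determined by its values on fields {\sl together with the residue maps} at discrete valuations. Theorem \ref{main} shows that the residues can be dropped, and that the result then holds for the whole triangulated category.

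I do not determine the essential image of $\M$. Nor do I know whether the single component $M\mapsto\M(M)_0$ is fully faithful on effective motives. The conjecture on admissible representations \cite[Conjecture 1.2]{R1} is not addressed.

The proof is an induction on the dimension of the source. The motive of a point is treated in \S\ref{calc}, by comparing generic and regular cochains on $BGL$. In \S\ref{exotic} one studies the {\sl exotic} classes on a $d$-dimensional variety $X$, that is, the Ext classes of representations modulo the motivic ones. By induction they depend only on the function field $L$ of $X$. So the symbols $\{t-s\}$ act on them, where $t\in L$ and $s$ is a new variable. Taking residues in $s$ splits an exotic class into eigenvectors for $t$. The Steinberg relation forces the eigenvalues to be additive and multiplicative, so a non-zero class can be localized at a point. A class localized at a point survives the trace for a finite map to $\PP^d$ which is \'etale there. But $\PP^d$ has no exotic classes.

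Several ideas are borrowed. Proposition \ref{acyclic} adapts the \v{C}ech argument of \cite{JR}. Complexes of points in general position go back to Suslin \cite{Sus}. Proposition \ref{tate} is modelled on the comparison of measurable and continuous cochains \cite{Moore}. That Steinberg relations detect valuations is the basis of the theory of rigid elements \cite{Ware,Efrat} and of birational anabelian geometry \cite{BT}, although no result of these theories is used here.

\subsection{Notations, conventions and terminology}
All abelian groups are tensored with $\Q$. The letters $K$ and $L$ denote finitely generated extensions of $k$. If $K\subset F$ then $G_K=\Aut(F/K)$, and $\RHom_{G_K}$ is computed in smooth representations.

The grading by $n$ is called the {\sl weight}. Signs follow the Koszul rule with respect to it. We put $W\{m\}_n=W_{n+m}$ for graded modules and $M\{m\}=M(m)[m]$ for motives.

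The class of $u\in L^{\times}$ is denoted by $\{u\}$, so $\{-u\}=\{u\}$. The Steinberg relation is used in the form
\begin{equation}\label{St}
\{x,y\}=\{x,y-x\}-\{y,y-x\}\qquad(x,y\in L^{\times},\ x\neq y).
\end{equation}

\section{Preliminaries on motives and functors on fields}
\subsection{Results used}
\begin{itemize}
\item[(M1)] \cite{Voe,CD} $\DM(K)$ is a stable presentably symmetric monoidal $\infty$-category. It is generated by the compact objects $M(X)\{n\}$, with $X$ smooth over $K$. The motive $M(X)$ is functorial for finite correspondences, and $M(\A^d)=\Q$. If $Z\subset X$ is smooth and closed of codimension $c$, the cone of $M(X-Z)\to M(X)$ is $M(Z)(c)[2c]$. For $L=K(Y)$ one has
$$\Hom_{\DM(L)}(M(X_L),M'_L)=\varinjlim_{U\subset Y}\Hom_{\DM(K)}(M(X\times U),M').$$
The complex $\RHom_{\DM(L)}(\Q,\Q\{n\})$ is $0$, $\Q$, $L^{\times}$ for $n<0$, $n=0$, $n=1$ respectively. Its $H^0$ is $K^M_n(L)$.

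\item[(M2)] \cite{Deg} $\DM(K)$ has a non-degenerate t-structure in which $M(X)$ lies in degrees $\le0$. Its heart is the category of cycle modules over $K$, and ${\mathcal H}^i(M)_n(L)=\Hom_{\DM(L)}(\Q,M_L\{n\}[i])$. For a cycle module $N$, the complex $\RHom(M(X),N\{n\})$ is Rost's complex $C(X,N)_n$, with terms $\bigoplus_{x\in X^{(c)}}N_{n-c}(\kappa(x))$.

\item[(M3)] \cite[Appendix B]{Ay} Identify $\DM^{\rm eff}(K)$ with the $\A^1$-local complexes. Forgetting transfers embeds it fully faithfully into the derived category of \'etale sheaves on smooth $K$-schemes.

\item[(M4)] \cite{Riou,CD} As a sheaf of spectra on smooth $K$-schemes, rational algebraic $K$-theory is $\bigoplus_{m\ge0}\Q(m)[2m]$. The cohomology sheaves of $\Q(m)$ vanish in degrees $>m$.
\end{itemize}

A cycle module $N$ has restrictions, corestrictions, an action of $K^M_*$, and residues $\partial_v$ \cite[\S\S1--2]{Rost}. The residues commute with unramified extensions. They satisfy $\partial_v(\{u\}x)=-\{\bar u\}\partial_vx$ for a unit $u$. If $x$ comes from a subfield of the valuation ring and $\pi$ is a uniformizer, then $\partial_vx=0$ and $\partial_v(\{\pi\}x)=\bar x$. Finally, there is an exact sequence
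\begin{equation}\label{line}
0\to N(L)\to N(L(s))\stackrel{\partial}{\to}\bigoplus_{b\in(\PP^1_L)^{(1)}}N(\kappa(b))\to N(L)\to0,
\end{equation}
whose last map is the sum of the corestrictions.

\subsection{The functor $\Phi$}\label{Phi}
Let $\cP_K$ be the abelian category of functors that assign to each finitely generated extension $L/K$ a graded module $V(L)$ over $\Lambda(L)=\bigwedge^{\bullet}L^{\times}$. For $K\subset F$, the functor
$$V\longmapsto V(F):=\varinjlim_{L\subset F}V(L)$$
from $\cP_K$ to $\Sm_{G_K}(\Lambda)$ is exact. Its right adjoint sends $W$ to $L\mapsto W^{G_L}$.

The transposition acts as $-1$ on $\Q\{1\}\otimes\Q\{1\}$. Hence, in graded motives with the Koszul rule, the free commutative algebra on $\Q\{1\}$ placed in weight 1 is $\bigoplus_{n\ge0}\Q\{n\}$. Inverting its generator gives a commutative algebra $P=\bigoplus_{n\in{\mathbb Z}}\Q\{n\}$. Put
$$\Phi M(L)=\RHom_{\DM(L)}(\Q,(M\otimes P)_L).$$
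This is a module over the commutative algebra $\Phi\Q(L)$, whose part of weight 1 is $L^{\times}$. Since $\Lambda(L)$ is the free commutative algebra on $L^{\times}$, we obtain a functor $\Phi:\DM(K)\to D(\cP_K)$. We set $\M(M)=\Phi M(F)$.

The functor $\Phi$ is t-exact. It commutes with direct sums, with twists $\{n\}$ and with extension of $K$. For $u\in K^{\times}$, it takes the morphism $M\to M\{1\}$ defined by $u$ to multiplication by $\{u\}$. For a cycle module $N$, the object $\Phi N$ is $N$ with its corestrictions and residues forgotten, and we denote it again by $N$.

\subsection{The modules $N[\Sigma]$}
Fix a cycle module $N$ over $k$. The induction requires a larger supply of coefficients.

A {\sl $K$-set} is a disjoint union $\Sigma=\coprod_{\sigma}\Spec K_{\sigma}$, where the $K_{\sigma}$ are finitely generated extensions of $K$. Put $\cO(\Sigma)=\prod K_{\sigma}$. When a scheme such as $\Sigma\times_KL$ or $\Sigma\times\PP^1$ is used as an $L$-set or a $K$-set, we mean the disjoint union of its points.

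Define $N[\Sigma]\in\cP_K$ by
$$N[\Sigma](L)=\bigoplus_zN(\kappa(z)),$$
where $z$ runs over the points of $\Sigma\times_KL$ with $\kappa(z)$ finite over $L$. Thus $N[\Sigma](F)=\bigoplus_{z\in\Sigma(F)}N(F)$. The restriction of $N[\Sigma]$ to extensions of $L$ is $N[\Sigma\times_KL]$.

Write $\Sigma=\Sigma^0\sqcup\Sigma^1$, where $\Sigma^0$ consists of the points that are finite over $K$. The direct summand $N[\Sigma^0]$ of $N[\Sigma]$ is a cycle module over $K$. There are three operations on the modules $N[\Sigma]$:
\begin{itemize}
\item restriction to a subset of $\Sigma$, which is projection onto a direct summand;
\item push-forward $g_*$ along a morphism $g$ of $K$-sets, given by corestrictions;
\item multiplication by $\{h\}$, for $h\in\cO(\Sigma)^{\times}$.
\end{itemize}
Each of them induces a morphism of cycle modules on the summands $N[\Sigma^0]$.

\begin{theorem}\label{tech}
For any $K$, any $K$-set $\Sigma$, any smooth $K$-variety $X$ and any $n$, the map
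$$\alpha:\RHom_{\DM(K)}(M(X),N[\Sigma^0]\{n\})\longrightarrow\RHom_{\cP_K}(\Phi M(X),N[\Sigma]\{n\})$$
is a quasi-isomorphism.
\end{theorem}

This is proved in \S\S\ref{calc}--\ref{exotic}. Theorem \ref{main} is deduced from it in \S\ref{end}.

\section{Some cohomological calculations}\label{calc}
\subsection{Acyclicity}
Let either $Y$ be an affine space and $B_p=Y^{p+1}$, or $Y=GL_r$ and $B_p=Y\backslash Y^{p+1}$. For non-empty $I\subseteq\{0,\dots,p\}$, the face map $B_p\to B_I$ is isomorphic to a projection whose fibre is a power of $Y$. By the {\sl pull-back} of a point we mean the generic point of its fibre.

\begin{lemma}\label{gap}
\begin{enumerate}
\item The augmented \v{C}ech complex $0\to N(L)\to N(L(Y))\to N(L(Y^2))\to\cdots$ is acyclic.
\item Let $T_p$ be sets of points of $\Sigma\times B_p$, none of which is pulled back from $\Sigma$. Suppose that, for each face map, a point lies in $T_p$ if and only if its pull-back lies in $T_{p+1}$. Then the complex $\bigoplus_{x\in T_{\bullet}}N(\kappa(x))$ is acyclic.
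\end{enumerate}
\end{lemma}
{\it Proof.} 1. The variety $Y$ is rational. Iterating the maps $x\mapsto\partial_{t=0}(\{t\}x)$ therefore gives a retraction $N(L'(Y))\to N(L')$, functorial in $L'$. Applied to the first factor of $Y^p$, it is a contracting homotopy.

2. Let $x\in T_p$ lie over $\sigma$, and let $Z\subset\Spec K_{\sigma}\times Y^{p+1}$ be the closure of its preimage. Let $I(x)$ be the set of those $j$ for which $Z$ is not a union of fibres of the projection omitting the $j$-th factor. Then $I(x)\ne\emptyset$, and $x$ is pulled back from $\Sigma\times B_I$ if and only if $I\supseteq I(x)$.

So the complex splits into summands indexed by the points $x_0\in T_m$ with $I(x_0)=\{0,\dots,m\}$. In degree $p$, the summand of $x_0$ is
$$\bigoplus_{I\subseteq\{0,\dots,p\},\ |I|=m+1}N(\kappa(x_0)(Y^{p-m})).$$
Its differential is the alternating sum of the insertions of a new index, which does not belong to $I$. Filter by $p-\min I$. This filtration is finite in each degree. In the associated graded complex only the insertions before $\min I$ survive, so that complex is a direct sum of complexes as in part 1. \qed

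\medskip
Part 2 applies to the complex $N[\Sigma^1](K(B_{\bullet}))$. It also applies to the terms $C^c(B_{\bullet},N[\Sigma^0])$ of Rost's complexes for each $c\ge1$.

\begin{proposition}\label{acyclic}
Let $W=N[\Sigma]$. Then $R\Gamma(G_L,W(F))=W(L)$ for any $K\subseteq L\subset F$. Consequently, for any $V\in D(\cP_K)$,
$$\RHom_{\cP_K}(V,W)=\RHom_{\Sm_{G_K}(\Lambda)}(V(F),W(F)).$$
\end{proposition}
{\it Proof.} Let $Y$ be an affine space. Apply Lemma \ref{gap} over $L$ to the two parts of the $L$-set $\Sigma\times_KL$. It shows that
\begin{equation}\label{cech}
0\to W(L)\to W(L(Y))\to W(L(Y^2))\to\cdots
\end{equation}
is exact. Thanks to corestrictions, $W$ also satisfies Galois descent. Any finitely generated extension of $L$ lies in a finite Galois extension of some $L(Y)$. So all the maps $W(L)\to W(F)$ are injective, and a $G_L$-invariant element of $W(F)$ comes from some $W(L(Y))$. Its two images in $W(L(Y^2))$ agree, so it comes from $W(L)$.

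Next we show by induction on $q>0$ that $H^q(G_L,W(F))=0$ for all $L$. The generic $F$-points of the varieties $Y_L^{p+1}$ span a resolution of $\Q$, since finitely many of them can be coned off by a sufficiently generic point of $Y$. This gives a spectral sequence
$$E_1^{p,j}=H^j(G_{L(Y^{p+1})},W(F))\Rightarrow H^{p+j}(G_L,W(F)).$$
By the induction assumption and (\ref{cech}), the restriction from $G_L$ to $G_{L(Y)}$ is injective on $H^q$. But any class vanishes on some open subgroup, and restriction to a subgroup of finite index is injective. So any class vanishes on some $G_{L(Y)}$, and is therefore zero.

The last assertion follows by adjunction. \qed

\subsection{Tate motives}
In this subsection $W=N[\Sigma]$, and we write $W_n$ for the representation $W_n(F)$. Any $w\in W(K)=N[\Sigma^0](K)$ defines a morphism of motives from $\Q$ to a twist of $N[\Sigma^0]$, to which we can apply $\M$.

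\begin{proposition}\label{tate}
For $m\ge1$, the resulting map $W_{n-m}(K)\to\RHom_{G_K}(\M(\Q)_m,W_n)$ is a quasi-isomorphism.
\end{proposition}
{\it Proof.} Let ${\mathcal N}$ be the homotopy invariant sheaf $X\mapsto H^0C(X,N[\Sigma^0])_n$. For any complex $A$ of \'etale sheaves on smooth $K$-schemes, taking stalks at $F$ gives a map
$$\theta_A:\RHom(A,{\mathcal N})\longrightarrow\RHom_{G_K}(A(F),W_n).$$
By (M3), the proposition says that $\theta_A$ is a quasi-isomorphism for $A=\Q\{m\}$.

First, $\Q(m)[2m]$ is a direct summand of $\Q[BGL]$. Indeed, represent $\bigoplus_{j\ge1}\Q(j)[2j]$ by a presheaf $S$ of reduced simplicial vector spaces. By (M4) and the plus construction, $\Q[BGL]\simeq\Q[S]$ on stalks. The algebra map
$$\Q[S]\longrightarrow\prod_{j\ge0}\Sym^jS,\qquad[a]\longmapsto(a^j/j!)_j,$$
is a quasi-isomorphism: the homology of each side is the free graded commutative algebra on $\pi_*S$, and the map is the identity on indecomposables. So $S$ is a summand of $\Q[BGL]$.

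It thus suffices to treat $A=\Q[B_{\bullet}]$ with $Y=GL_r$. The source of $\theta_A$ is then the total complex of $C(B_{\bullet},N[\Sigma^0])_n$.

The subcomplex of $A(F)$ spanned by the generic $F$-points of the $B_p$ is quasi-isomorphic to $A(F)$. Indeed, both are the $Y(F)$-coinvariants of free resolutions of $\Q$. For the subcomplex, the resolution is spanned by the tuples $(g_0,\dots,g_p)$ with generic image in $B_p$, and finitely many such tuples can be coned off by a sufficiently generic point of $Y$.

By Proposition \ref{acyclic}, the target of $\theta_A$ is therefore $W_n(K(B_{\bullet}))$, and $\theta_A$ is the restriction to generic points. Its kernel consists of the terms $C^c$ with $c\ge1$. Its cokernel is $N[\Sigma^1]_n(K(B_{\bullet}))$. Both are acyclic by Lemma \ref{gap}. \qed

\begin{corollary}\label{point}
Let $V$ be any smooth representation of $G_K$.
\begin{enumerate}
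\item Multiplication induces $\RHom_{G_K}(V,W_n)\simeq\RHom_{G_K}(V\otimes F^{\times},W_{n+1})$.
\item $\RHom_{G_K}(V\otimes\Sym^pF^{\times},W_n)=0$ for $p\ge2$.
\item Theorem \ref{tech} holds for $X=\Spec K$.
\end{enumerate}
\end{corollary}
{\it Proof.} Any $V$ has a resolution by sums of modules $\Q[G_K/G_L]$. We may replace $(K,\Sigma)$ by $(L,\Sigma\times_KL)$, so a statement of this kind need only be checked for $V=\Q$. Then part 1 follows from Proposition \ref{acyclic} and the case $m=1$ of Proposition \ref{tate}.

For $m\ge1$, consider the maps
\begin{multline*}
W_{n-m}(K)\to\RHom_{G_K}(\M(\Q)_m,W_n)\\
\to\RHom_{G_K}(\Lambda_m,W_n)\to\RHom_{G_K}((F^{\times})^{\otimes m},W_n).
\end{multline*}
The first is invertible by Proposition \ref{tate}. The composite is invertible by part 1. The last is split injective. Hence all three are invertible, which gives part 2.

It also shows that the cone $C$ of $\Lambda\to\M(\Q)$ satisfies $\RHom_{G_K}(V\otimes C_m,W_n)=0$ for all $V$, $m$, $n$. (For $m\le0$ one has $C_m=0$.) By the bar resolution of the $\Lambda$-module $C$, we get $\RHom(C,W(F)\{n\})=0$ in $\Sm_{G_K}(\Lambda)$. Therefore
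$$\RHom(\M(\Q),W(F)\{n\})=\RHom(\Lambda,W(F)\{n\})=W_n(K).$$
In view of Proposition \ref{acyclic}, this is part 3. \qed

\section{Exotic classes}\label{exotic}
We now prove Theorem \ref{tech} by induction on $\dim X$. Throughout this section $d\ge0$ is fixed, and {\sl the theorem is assumed in dimensions $<d$, for all $K$ and $\Sigma$}.

\subsection{The groups $Q(L/K,\Sigma)$}
Let $X$ be a smooth irreducible $K$-variety of dimension $d$, with function field $L$. Put
$$E(X)=\bigoplus_{i,n}\Hom_{D(\cP_K)}(\Phi M(X),N[\Sigma]\{n\}[i]).$$
By the Gysin triangles and the induction assumption, the cone of $\alpha$ does not change when $X$ is replaced by a dense open subset $U$. In the limit over $U$, the source of $\alpha$ becomes $N[\Sigma^0](L)$, placed in degree 0. The map $\alpha$ is injective on it, as one sees by evaluating at the tautological element of $H^0\Phi M(U)(L)$. So the total cohomology of the cone, over all weights, is
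$$Q(L/K,\Sigma):=\varinjlim_UE(U)\big/N[\Sigma^0](L).$$
We call its elements {\sl exotic classes}, and we have to show that they vanish. As $M(\A^d)=\Q$, Corollary \ref{point} gives
\begin{equation}\label{rational}
Q(L/K,\Sigma)=0\quad\mbox{if $L/K$ is purely transcendental.}
\end{equation}

The following operations act on exotic classes.

\smallskip
(a) {\sl Operations on the source.} The motivic cohomology of $U$ acts on $M(U)$, so $Q(L/K,\Sigma)$ is a graded $K^M_*(L)$-module. For a finite extension $L'/L$ there is a restriction map, which is injective because of transfers. If $L'/L$ is Galois with group $\Gamma$, then $\Gamma$ acts semi-linearly on $Q(L'/K,\Sigma)$, and $\sum_{\gamma\in\Gamma}\gamma$ factors through $Q(L/K,\Sigma)$.

\smallskip
(b) {\sl Operations on the coefficients.} These are restriction to subsets of $\Sigma$, push-forward, and multiplication by $\{h\}$ for $h\in\cO(\Sigma)^{\times}$. They commute with (a), up to Koszul signs. For $u\in K^{\times}$ the two meanings of $\{u\}$ agree.

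\smallskip
(c) {\sl Base change.} Let $K'/K$ be such that $L\otimes_KK'$ and all $K_{\sigma}\otimes_KK'$ are domains. Let $L'$ and $K'_{\sigma}$ be their fraction fields, and put $\Sigma'=\coprod\Spec K'_{\sigma}$. Restrict functors to extensions of $K'$, and project $N[\Sigma\times_KK']$ onto $N[\Sigma']$. This gives a map $Q(L/K,\Sigma)\to Q(L'/K',\Sigma')$. These maps are transitive, and compatible with (a), with restriction to subsets and with multiplication by $\{h\}$. We use them only for embeddings between purely transcendental extensions of a given field. A class and its images are denoted by the same letter.

\subsection{Residues}
Take $K'=K(s)$, so that $\Sigma'=\coprod\Spec K_{\sigma}(s)$. An element $b\in\cO(\Sigma)$ is identified with a section $\Sigma\to\Sigma\times\PP^1$, and so is $\infty$.

\begin{lemma}\label{residue}
There is a map $\res:Q(L(s)/K(s),\Sigma')\to Q(L/K,\Sigma\times\PP^1)$, of weight $-1$, with the following properties.
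\begin{enumerate}
\item It commutes with restriction to subsets of $\Sigma$ and with the substitution $s\mapsto1/s$. It commutes with base change from $K$ to $K(a)$, in the following sense: the base change of $\res y$ is the restriction to $(\Sigma\times\PP^1)'$ of the residue of the base change of $y$.
\item $\res(\{f\}y)=-\{f\}\res y$ for $f\in L^{\times}$. The same holds for $f\in\cO(\Sigma')^{\times}$, over those points of $\Sigma\times\PP^1$ where $f$ has neither a zero nor a pole.
\item If $c\in Q(L/K,\Sigma)$ and $b\in\cO(\Sigma)$, then $\res c=0$ and $\res(\{b-s\}c)=b_*c-\infty_*c$.
\item ${\rm pr}_*\res y=0$, where ${\rm pr}:\Sigma\times\PP^1\to\Sigma$ is the projection.
\end{enumerate}
\end{lemma}
{\it Proof.} Let $U$ run over the dense open subsets of $X$. By the induction assumption over $K(s)$, the cone of $\alpha$ for $U_{K(s)}$ has cohomology $Q(L(s)/K(s),\Sigma')$. Note that $(\Sigma')^0=\Sigma^0\times_KK(s)$. The limit of the sources of $\alpha$ is therefore Rost's complex of $\Spec(L\otimes_KK(s))$ with coefficients in $N[\Sigma^0]$. This scheme is a localization of $\A^1_L$, so by (\ref{line}) that complex has cohomology only in degree 0. Hence
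\begin{equation}\label{extend}
Q(L(s)/K(s),\Sigma')=\varinjlim_UE(U_{K(s)})\big/\varinjlim_UH^0C(U_{K(s)},N[\Sigma^0]).
\end{equation}
Thus every exotic class has a representative on an open set defined over $K$.

Define an exact functor $j:\cP_{K(s)}\to\cP_K$ by $jV(L_1)=V(L_1(s))$. There is a natural map $\Phi M\to j\Phi(M_{K(s)})$. There is also a morphism
$$\partial:jN[\Sigma']\longrightarrow N[\Sigma\times\PP^1]\{-1\},$$
defined as follows. The module $N[\Sigma'](L_1(s))$ has a summand $N(\kappa(z)(s))$ for each point $z$ of $\Sigma\times_KL_1$ that is finite over $L_1$. On this summand, $\partial$ is the map of (\ref{line}) for the field $\kappa(z)$. On the remaining summands $\partial$ is zero. This is natural in $L_1$, because the relevant extensions of valuations are unramified.

For $y\in E(U_{K(s)})$, of degree $i$ and weight $n$, let $\res y$ be the composite
$$\Phi M(U)\to j\Phi M(U_{K(s)})\stackrel{jy}{\longrightarrow}jN[\Sigma']\{n\}[i]\stackrel{\partial}{\longrightarrow}N[\Sigma\times\PP^1]\{n-1\}[i].$$

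Suppose that $y$ belongs to the denominator of (\ref{extend}). Then it is given by a section of $N[\Sigma^0]$ over $U\times O$, for some dense open $O\subseteq\A^1_K$. Equivalently, it is a morphism from $M(U)$ to a twist of the cycle module
$$N'=\underline{\Hom}(M(O),N[\Sigma^0]),\qquad N'(L_1)=H^0C(O_{L_1},N[\Sigma^0]).$$
On $N'\subset jN[\Sigma']$, the map $\partial$ is the sum of the residues at the finitely many points of $\PP^1_K-O$. This is a morphism of cycle modules. So $\res y$ lies in the image of $\alpha$, and $\res$ is well defined on exotic classes.

Property 1 and the first half of property 2 express the naturality of the construction. The second half of property 2 is the rule $\partial_v\{u\}=-\{\bar u\}\partial_v$. For $c$ as in property 3, the map $\Phi M(U)\to jN[\Sigma']\{n\}[i]$ is $c$ followed by the inclusion $N[\Sigma]\to jN[\Sigma']$. So property 3 follows from the rules for residues of constant elements. Property 4 follows from (\ref{line}). \qed

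\medskip
For $b\in\cO(\Sigma)$, let $\partial_{s=b}\,y\in Q(L/K,\Sigma)$ be the restriction of $\res y$ to the section $b$. Let $c\in Q(L/K,\Sigma)$, and let $u,u'\in\cO(\Sigma')^{\times}$ be units along $s=b$. By properties 2 and 3, the operator $\partial_{s=b}$ kills $c$, $\{u\}c$ and $\{u,u'\}c$, while
\begin{equation}\label{tame}
\partial_{s=b}(\{b-s\}c)=c,\qquad\partial_{s=b}(\{b-s,u\}c)=\{u(b)\}c.
\end{equation}

\subsection{Eigenvectors}
Let $t\in L$ and $b\in\cO(\Sigma)$. A class $c\in Q(L/K,\Sigma)$ is a {\sl $(t,b)$-eigenvector} if
$$\{t-s\}c=\{b-s\}c\quad\mbox{in }Q(L(s)/K(s),\Sigma').$$
By base change along $s\mapsto a$, we then have $\{t-a\}c=\{b-a\}c$ for every non-constant $a\in K(s,s')$. Restriction to a subset of $\Sigma$ preserves eigenvectors.

\begin{lemma}\label{indep}
Let $c_j$ be $(t,b_j)$-eigenvectors with $c_1+\dots+c_m=0$. If $b_j-b_1$ is invertible for all $j\ne1$, then $c_1=0$. In particular, a class that is both a $(t,b)$-eigenvector and a $(t,b')$-eigenvector vanishes where $b\neq b'$.
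\end{lemma}
{\it Proof.} Multiply the relation by $\{t-s\}$ and apply $\partial_{s=b_1}$. \qed

\medskip
For $t\in L$ and any $c\in Q(L/K,\Sigma)$, put
$$\rho_tc=\res(\{t-s\}c)+\infty_*c\ \in Q(L/K,\Sigma\times\PP^1).$$

\begin{lemma}\label{decomp}
\begin{enumerate}
\item ${\rm pr}_*\rho_tc=c$.
\item If $c$ is a $(g,b)$-eigenvector, then so is $\rho_tc$.
\item The restriction of $\rho_tc$ to $\Sigma\times\A^1$ is a $(t,x)$-eigenvector, where $x$ is the coordinate on $\A^1$.
\item The restriction $c_{\infty}$ of $\rho_tc$ to $\Sigma\times\{\infty\}$ is zero if $t=0$. Otherwise it is a $(1/t,0)$-eigenvector, and $\{t-a\}c_{\infty}=\{t\}c_{\infty}$ for every non-constant $a\in K(s,s')$.
\end{enumerate}
\end{lemma}
{\it Proof.} Part 1 is Lemma \ref{residue}(4). By Lemma \ref{residue}(1) and (2), the map $\rho_t$ commutes with base change and with multiplication by symbols from $L^{\times}$ and $\cO(\Sigma)^{\times}$. Part 2 follows by applying $\rho_t$, over $K(a)$, to the identity $\{g-a\}c=\{b-a\}c$.

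For part 3, let $a$ be a new variable. We work over $K(a)$, on the set $(\Sigma\times\A^1)'$, where $x-a$ is invertible. By (\ref{St}),
$$\{t-s,t-a\}=\{s-a,t-a\}-\{s-a,t-s\}.$$
Using Lemma \ref{residue}(2), we get
\begin{align*}
\{t-a\}\rho_tc&=\res(\{t-s\}\{t-a\}c)\\
&=-\{x-a\}\res(\{t-a\}c)+\{x-a\}\res(\{t-s\}c).
\end{align*}
The first term vanishes, since $\{t-a\}c$ is defined over $K(a)$. The second is $\{x-a\}\rho_tc$.

For part 4, note that $\rho_0c=0_*c$. If $t\ne0$, then
$$\{t-s\}=\{t\}+\{s\}+\{1/t-1/s\}.$$
By Lemma \ref{residue}(1) and (3), this gives $\rho_tc=\iota_*\rho_{1/t}c$, where $\iota$ is the inversion of $\PP^1$. So $c_{\infty}$ is a $(1/t,0)$-eigenvector by part 3. Hence $\{1/t-1/a\}c_{\infty}=-\{a\}c_{\infty}$, and the displayed identity with $a$ in place of $s$ gives the last assertion. \qed

\begin{lemma}\label{ring}
Let $c$ be a $(t_j,b_j)$-eigenvector for $1\le j\le r$. Then, for any polynomial $f$ over $K$, it is an $(f(t_1,\dots,t_r),f(b_1,\dots,b_r))$-eigenvector.
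\end{lemma}
{\it Proof.} Constants are covered by (b). Scalar multiples are covered by the identity $\{ut-us\}=\{u\}+\{t-s\}$. Since $4tg=(t+g)^2-(t-g)^2$, it remains to treat sums and squares.

Let $c$ be a $(t,b)$-eigenvector and a $(g,b')$-eigenvector. Let $(h,\beta)$ be either $(t+g,b+b')$ or $(t^2,b^2)$. It suffices to show that $\rho_hc$ vanishes outside the section $\beta$. For then $\rho_hc=\beta_*c$ by Lemma \ref{decomp}(1), and $c$ is an $(h,\beta)$-eigenvector by Lemma \ref{decomp}(3).

Replace $c$ by the finite or the infinite part of $\rho_hc$ outside that section. By Lemma \ref{decomp}, it is still a $(t,b)$-eigenvector and a $(g,b')$-eigenvector, and one of the following holds for all non-constant $a\in K(s,s')$:
\begin{itemize}
\item[(i)] $\{h-a\}c=\{x-a\}c$, where $x-\beta$ is invertible;
\item[(ii)] $\{h-a\}c=\{h\}c$.
\end{itemize}
We have to show that $c=0$.

Let $h=t+g$. By (\ref{St}),
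$$\{t-s,g-s'\}=\{t-s,h-s-s'\}-\{g-s',h-s-s'\}.$$
Apply this to $c$. In case (i) we get
$$\bigl(\{b-s,b'-s'\}-\{b-s,x-s-s'\}+\{b'-s',x-s-s'\}\bigr)c=0.$$
By (\ref{tame}), applying $\partial_{s=b}$ over $K(s')$ gives $\{b'-s'\}c=\{x-b-s'\}c$. In case (ii) we get
$$\{b-s,b'-s'\}c-\{b-s\}\{h\}c+\{b'-s'\}\{h\}c=0,$$
and $\partial_{s=b}$ gives $\{b'-s'\}c=\{h\}c$. In both cases, applying $\partial_{s'=b'}$ gives $c=0$.

Let $h=t^2$. Then $\{h-s^2\}c=\{b-s\}c+\{b+s\}c$. Apply $\partial_{s=b}$. The left side gives zero, in both cases (i) and (ii). The right side gives $c$ where $b\neq0$, and $2c$ where $b=0$. So $c=0$. \qed

\subsection{Valuations}
Call a subset $A\subseteq L$ {\sl spectral} if, for each finite $S\subseteq A$, there are a $K$-set $\Sigma$ and a non-zero class in $Q(L/K,\Sigma)$ that is an eigenvector for every $t\in S$.

\begin{lemma}\label{val}
Every spectral set is contained in a spectral valuation ring of $L$ containing $K$.
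\end{lemma}
{\it Proof.} By Zorn's lemma it lies in a maximal spectral set $R$. By Lemma \ref{ring}, $R$ is a $K$-subalgebra of $L$. Suppose that $t\in L^{\times}$ and that neither $t$ nor $1/t$ lies in $R$. By maximality, there is a finite $S\subset R$ such that neither $S\cup\{t\}$ nor $S\cup\{1/t\}$ is spectral.

Let $c\ne0$ be an eigenvector for $S$. Then $\rho_tc\ne0$ by Lemma \ref{decomp}(1), so its finite part or its infinite part is non-zero. By Lemma \ref{decomp}(2)--(4), this makes one of the two sets spectral, a contradiction. \qed

\begin{proposition}\label{vanish}
$Q(L/K,\Sigma)=0$.
\end{proposition}
{\it Proof.} Suppose not. Then the empty set is spectral, so there is a spectral valuation ring $R$ of $L/K$. Let $Y$ be a smooth projective model of $L/K$, which exists by Hironaka's theorem. Let $y_0$ be a closed point in the closure of the centre of $R$.

By Bertini's theorem, a general linear projection $\pi:Y\to\PP^d$ is finite, and is \'etale over an affine neighbourhood $U$ of $\pi(y_0)$. As $K$ is infinite, $\pi$ can be chosen over $K$. Then $\cO(U)\subset R$, so $\cO(U)$ is spectral.

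Put $L_0=K(\PP^d)$. Let $L'$ be a Galois closure of $L/L_0$, with group $\Gamma$. The normalization $U'$ of $U$ in $L'$ is affine, and is an \'etale $\Gamma$-covering of $U$. Restriction from $L$ to $L'$ is injective and preserves eigenvectors, so $\cO(U)$ is spectral in $L'$. By Lemma \ref{val}, it lies in a spectral valuation ring of $L'$. That ring is integrally closed, so it contains $\cO(U')$.

Hence there is a non-zero class $c\in Q(L'/K,\Sigma)$, for some $\Sigma$, that is an eigenvector for a finite set of generators of $\cO(U')$. By Lemmas \ref{ring} and \ref{indep}, $c$ vanishes at the points of $\Sigma$ where the eigenvalues fail to satisfy one of the finitely many equations of $U'$. Discard these points. The eigenvalues then define a morphism $y:\Sigma\to U'$, and $c$ is a $(t,y^*t)$-eigenvector for every $t\in\cO(U')$.

The group $\Gamma$ acts freely on the geometric points of $U'$, and $K$ is infinite. So $U'$ is covered by finitely many open sets of the form
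$$U'_t=\{\gamma^{-1}t\neq t\mbox{ for all }\gamma\neq1\},\qquad t\in\cO(U').$$
Restricting to a subset of $\Sigma$ on which $c$ is still non-zero, we may assume that $y$ factors through one such $U'_t$.

For each $\gamma\in\Gamma$, the class $\gamma c$ is a $(t,y^*\gamma^{-1}t)$-eigenvector. For $\gamma\ne1$, its eigenvalue differs everywhere from $y^*t$. On the other hand $\sum_{\gamma}\gamma c=0$, because $\sum_{\gamma}\gamma$ factors through $Q(L_0/K,\Sigma)$, which is zero by (\ref{rational}). Lemma \ref{indep} now gives $c=0$, a contradiction. \qed

\medskip
This completes the induction, and proves Theorem \ref{tech}.

\section{Proof of Theorem \ref{main}}\label{end}
1. We have to show that $\RHom(M,M')\to\RHom(\M(M),\M(M'))$ is a quasi-isomorphism. The functor $\M$ commutes with direct sums and twists, so we may take $M=M(X)$ with $X$ smooth.

If $M'$ is a cycle module, the claim follows from Proposition \ref{acyclic} and Theorem \ref{tech}, with $K=k$ and $\Sigma=\Spec k$. It therefore holds for bounded $M'$. Both $M(X)$ and $\M(X)$ lie in degrees $\le0$, so each cohomology group on either side depends only on some truncation $\tau^{\le m}M'$. Thus the claim holds whenever $M'$ is bounded below.

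In general $M'=\holim_m\tau^{\ge-m}M'$, since Rost's complexes have finite length. It remains to see that $C=\M(M')$ maps isomorphically to $C'=\holim_m\tau^{\ge-m}C$. By Proposition \ref{acyclic},
$$H^i(G_L,\tau^{\ge-m}C)=H^i(C)^{G_L}\quad\mbox{for }m\ge-i.$$
Hence $H^i(G_L,C')=H^i(C)^{G_L}$. Passing to the direct limit over $L$ gives $H^i(C')=H^i(C)$.

\smallskip
2. Apply part 1 to $H^p(X,\Q(q))=\Hom(M(X),\Q\{q\}[p-q])$ and to $CH^q(X)=H^qC(X,K^M_*)_q$.

\smallskip
3. This is the comparison of $\Hom$ and $\Ext^1$ in the hearts, since $\M$ is t-exact and fully faithful.

\smallskip
4. Put $A=\M(M)$ and $W=\M(M')$. By the truncation argument of part 1, assertions 1 and 2 of Corollary \ref{point} extend from cycle modules to $W$. Taking colimits, they extend to complexes $V$.

Use the Koszul resolution of $A$ by the modules $\Lambda\otimes\Sym^pF^{\times}\otimes A$, $p\ge0$. The terms with $p\ge2$ contribute nothing. So $\RHom(A,W)$ is the fibre of
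$$\prod_n\RHom_G(A_n,W_n)\longrightarrow\prod_n\RHom_G(F^{\times}\otimes A_n,W_{n+1})\simeq\prod_n\RHom_G(A_n,W_n).$$
This map is the difference of the identity and of the transition maps
$$\RHom_G(A_{n+1},W_{n+1})\to\RHom_G(F^{\times}\otimes A_n,W_{n+1})\simeq\RHom_G(A_n,W_n).$$
Its fibre is therefore the required homotopy limit. \qed

\medskip
{\sc Remark.} Multiplication by $\{t-s\}$ raises the weight, and $\res$ lowers it again. So the argument uses all components $\M(M)_n$ together. This is why it does not decide whether $M\mapsto\M(M)_0$ is fully faithful on effective motives.

\end{document}
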